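# An asymptotically exact likelihood and a sharp white noise threshold for nonlinear locally stationary processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A randomly weighted local periodogram is introduced whose law is Gaussian up to a vanishing total variation error. The approximating law depends on the process only through its time-varying spectral density, and the error bound is uniform over a nonparametric class of nonlinear, non-Gaussian locally stationary processes. This yields a likelihood that is asymptotically correct for every prior, with calibrated credible sets, valid Bayes factors and adaptive optimal contraction rates. We then ask when such a series can be transformed into a complete observation of its spectrum in bivariate Gaussian white noise. Let the dependence decay with polynomial order $a\ge1$, and let the spectrum have smoothness $s_1$ in time and $s_2\ge a+1$ in frequency. Given enough moments, the transformation exists if $(1+\frac1{2a})/s_1+1/s_2<2$. Under the reverse strict inequality no transformation exists, however large the constant noise level.

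## 1 Introduction

Likelihood inference for the spectrum of a time series faces a basic difficulty: unless the series is Gaussian, the spectrum does not determine its distribution. The usual remedy is Whittle's approximation, which treats periodogram ordinates as independent exponential variables. For stationary Gaussian series it is justified by contiguity (Choudhuri et al., 2004) and by asymptotic equivalence in Le Cam's sense (Golubev et al., 2010).

Many series, however, are neither stationary nor Gaussian. The locally stationary processes of Dahlhaus (1997) and their nonlinear versions (Zhou and Wu, 2009; Dahlhaus et al., 2019) have a time-varying power spectral density (tv-PSD) $f(u,\lambda)$. Tang, Kirch, Lee and Meyer (2023) proposed a dynamic Whittle likelihood for it. For linear processes with a continuously differentiable tv-PSD they proved posterior consistency and the contraction rate $T^{-1/12}$.

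Contraction does not show that posterior probabilities can be trusted. Proposition 2.1 below shows that a 95% credible interval from the unthinned dynamic Whittle likelihood can have limiting coverage 83%, even for independent Gaussian data. In applications, calibration is sought by tempering the likelihood (Vajpeyi et al., 2026).

Credible sets and adaptation are best understood in the Gaussian white noise model (Castillo and Nickl, 2013; Szabó et al., 2015; Ray, 2017). The closest earlier result to ours is due to Butucea, Meister and Rohde (2024). They proved that *Gaussian* locally stationary processes are asymptotically equivalent to bivariate white noise with drift $\ln f$. Their Gaussian approximation requires the effective dimension $d$ to satisfy $d^{10}\ln T=o(T)$. For nonlinear processes, Yang and Zhou (2022) obtained simultaneous confidence regions on a time-frequency grid. We know of no likelihood for such processes that has been shown to be valid for general priors.

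We construct such a likelihood by modifying the statistic. Random weights cancel the effect of the unknown cumulants up to any fixed order, and Gaussian noise with a data-dependent covariance supplies the missing variance. The dimension of the statistic can approach $T^{2/3}$ when $a=1$, and it can be $T^{1-\epsilon}$ when $a$ is large. No lower bound on $f$ and no regularity in time of the higher-order moments are needed.

We also determine the limit of every construction of this kind. Retaining all information on a spectrum of smoothness $(s_1,s_2)$ takes about $T^{1/(2s_1)+1/(2s_2)}$ time-frequency cells. The uncertainty principle therefore suggests the boundary $1/s_1+1/s_2=2$. For nonlinear processes with $s_2\ge a+1$ the boundary is instead
$$\Big(1+\frac1{2a}\Big)\frac1{s_1}+\frac1{s_2}=2 .$$
The extra term comes from fourth-order dependence that leaves the spectrum unchanged but cannot be removed from the data.

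Section 2 defines the likelihood, Section 3 states the results and Section 4 discusses what remains open. The supplementary material relates our assumptions to the standard ones and contains the proofs.

## 2 A Gaussian likelihood for the tv-PSD

We first show why a new likelihood is needed. The moving periodogram of order $m$ is
$$\mathrm{MI}_t=\frac1{2\pi(2m+1)}\Big|\sum_{k=0}^{2m}X_{k+t-m}\,e^{-2\pi\mathrm i kj(t)/(2m+1)}\Big|^2,\qquad j(t)=1+((t-1)\bmod m).$$
The dynamic Whittle likelihood with thinning factor $i$ uses the times $\mathcal T_i=\{1\le t\le T:(t-1)\bmod im<m\}$. It treats these $\mathrm{MI}_t$ as independent exponentials with means $f(t/T,2j(t)/(2m+1))$.

**Proposition 2.1.** *Let the $X_t$ be i.i.d. with mean $0$, variance $1$ and fourth moment $\mu_4\in(1,\infty)$. Let $i\in\{1,2\}$, $2m\mid T$, $m\to\infty$ and $m/T\to0$. Put the prior $\mathrm d\tau/\tau$ on the constant spectra $f\equiv\tau$. Then the equal-tailed dynamic Whittle credible interval of level $2\Phi(z)-1$ has limiting coverage $2\Phi\big(z\sqrt{i/(\mu_4-1)}\big)-1$.*

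The coverage thus depends on a feature of the process that lies outside the spectrum.

From now on $X_t=G_{t,T}(\varepsilon_t,\varepsilon_{t-1},\dots)$, $t=1,\dots,T$, where the $\varepsilon_s$ are independent random elements and $\mathrm EX_t=0$. A superscript $(s)$ indicates that $\varepsilon_s$ has been replaced by an independent copy. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_q$ for the $L^q(\mathrm P)$-norm. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. Dependence is measured as in Wu (2005), by
$$\delta(j)=\max_t\|X_t-X_t^{(t-j)}\|_q .$$

**Assumption $\mathcal A$.1.** *For some $q\ge8$ and $a\ge1$, $\Theta(k):=\sum_{j\ge k}\delta(j)\le M(1+k)^{-a}$ for all $k\ge0$.*

Let $e_0=1$ and $\nu_0=1/(2\pi)$. For $h\ge1$ let $e_h(\lambda)=\sqrt2\cos(\pi h\lambda)$ and $\nu_h=\sqrt2/(2\pi)$. The true tv-PSD is $f_0(u,\lambda)=\sum_{h\ge0}\nu_hc(u,h)e_h(\lambda)\in L_2([0,1]^2)$, where $c(u,h)$ is the local autocovariance.

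**Assumption $\mathcal A$.2.** *For some $\alpha\in(0,1]$, all $u\in[0,1]$ and all $1\le H\le t\le T$,*
$$\Big(\sum_{0\le h<H}\big(\mathrm EX_tX_{t-h}-c(u,h)\big)^2\Big)^{1/2}\le M\big(|u-t/T|+H/T\big)^\alpha .$$

Section A shows that the usual definitions of local stationarity imply this condition.

Fix an integer $D\ge1$ and divide $[0,1]$ into $B$ equal *blocks*. Let $\psi_1,\dots,\psi_{DB}$ be the normalized Legendre polynomials of degree less than $D$ on the blocks. The functions $\psi_j(u)e_h(\lambda)$ with $h<H$ are an orthonormal basis of a space $\mathcal S_{B,H}$ of dimension $d=DBH$. For $f\in L_2$ let $f^{B,H}$ be its projection on this space and $\theta(f)\in\mathbb R^d$ its coefficient vector.

**Definition 1** (Local periodogram coefficients)**.** Put $p=q/2$ and $R=\lceil p\rceil-1$. Choose an integer $b\ge H$ and a multiple $n$ of $B$ such that $\ell:=\lfloor T/(nR)\rfloor\ge4b$. Let $J_g=((g-1)/n,g/n]$ for $g=1,\dots,n$.

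In $\{t:t/T\in J_g\}$ choose $R$ successive disjoint stretches of length $\ell$, called the *cells* $(g,1),\dots,(g,R)$. The *core* of a cell consists of its last $\ell-2b$ points. Define
$$I_{g,i}(\lambda)=\sum_{h<H}\frac{\nu_he_h(\lambda)}{\ell-2b}\sum_{t\in\mathrm{core}(g,i)}X_tX_{t-h},\qquad Z_{g,i}=\sqrt T\,\theta\big(1_{J_g}(u)I_{g,i}(\lambda)\big).$$
Finally put $\bar Z_g=R^{-1}\sum_iZ_{g,i}$ and $\Sigma_T=\mathrm{Cov}(\sum_g\bar Z_g)$.

The vector $T^{-1/2}\sum_g\bar Z_g$ is an ordinary projection estimator of $\theta(f_0)$. We replace its equal weights by random ones. Their design uses the polynomial
$$F(x)=\sum_{A\subset\{1,\dots,R\}}\frac{(R-|A|)!}{R!}\prod_{i\in A}x_i ,\qquad x\in\mathbb R^R .$$
It is affine in each variable and satisfies $F(c,\dots,c)=\sum_{k\le R}c^k/k!$.

**Lemma 2.2.** *For every $\kappa>0$ there is a random pair $(w,\tau)\in\mathbb R^R\times[0,\infty)$ with finitely many values such that $\sum_iw_i=1$, $\mathrm E\tau\le(1+\kappa)/(R(R-1))$ and, as $x\to0$,*
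$$\mathrm E\exp\Big(w^\top x-\frac\tau2\sum_i(x_i-\bar x)^2\Big)=F(x)+O(|x|^{R+1}).\tag{2.1}$$

**Definition 2** (Gaussian likelihood)**.** Fix $\eta>0$ and a non-random positive definite $d\times d$ matrix $V$. Independently of the data and of each other, draw $\xi\sim N(0,I_d)$ and $n$ copies $(w_g,\tau_g)$ of the pair in Lemma 2.2 with $\kappa=\eta/(48M^4)$. Put
$$S=\sum_{g,i}w_{g,i}Z_{g,i},\qquad\Gamma=\sum_{g,i}\tau_g(Z_{g,i}-\bar Z_g)(Z_{g,i}-\bar Z_g)^\top,\tag{2.2}$$
and let $Y=T^{-1/2}\big(S+(V-\Gamma)_+^{1/2}\xi\big)$, where $(\cdot)_+$ sets negative eigenvalues to zero. The likelihood is
$$L_T(f)=\exp\Big(-\frac T2\big(Y-\theta(f)\big)^\top V^{-1}\big(Y-\theta(f)\big)\Big).$$

Several ingredients have precedents. Moment-matching weights are familiar from the wild bootstrap (Mammen, 1993), and multi-affine substitutes for the exponential go back to McLeish (1974). Padding a quadratic variation with Gaussian noise is used in martingale couplings (Belloni and Oliveira, 2018; Cattaneo et al., 2022). Lou et al. (2024) transform location models with a *known* noise law into Gaussian ones.

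Smoothness of $f_0$ beyond $\mathcal A$.2 is needed only when the entire function is the target.

**Assumption $\mathcal A$.3.** *$\|f_0-f_0^{B,H}\|_{L_2}\le M(B^{-s_1}+H^{-s_2})$ for all integers $B,H\ge1$.*

For $s_1\le D$ this holds on anisotropic Hölder balls of spectra, regarded as even periodic functions of frequency.

## 3 Bayesian inference for the tv-PSD

Unless stated otherwise, constants $C$ depend only on $a,q,M,D,\eta$ and the law of $(w,\tau)$.

### 3.1 Exactness of the likelihood

**Theorem 3.1.** *Under Assumptions $\mathcal A$.1 and $\mathcal A$.2 we have $\|\Sigma_T\|\le12M^4$. For every $V\succeq\Sigma_T+\eta I$,*
$$d_{TV}\big(\mathcal L(Y),\,N(\theta(f_0),V/T)\big)\le C\epsilon_T,\qquad\epsilon_T=\frac{\sqrt T}{n^{\alpha}}+\frac{\sqrt B}{b^{a}}+n\Big(\frac{BH\ln T}n\Big)^{q/4}.$$

The choice $V=\sigma^2I$ with $\sigma^2\ge12M^4+\eta$ is valid for all these processes at once. Any better bound on $\Sigma_T$ may be used instead, so the randomization itself costs an arbitrarily small amount of variance.

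As an example, let $a=\alpha=1$, $B=H=b\asymp T^\rho$ and $n\asymp T^{1-\rho}$ with $0<\rho<1/3$. Then $\epsilon_T\to0$ whenever $q>4(1-\rho)/(1-3\rho)$.

### 3.2 The white noise threshold

Let $Q_{f,\sigma}$ be the law of the white noise observation
$$\mathrm d\mathbb Y(u,\lambda)=f(u,\lambda)\,\mathrm du\,\mathrm d\lambda+\sigma T^{-1/2}\,\mathrm d\mathbb W(u,\lambda),\qquad(u,\lambda)\in[0,1]^2 .$$
For $s_1,s_2\in(0,\infty)$ let $\mathcal C_T$ be the class of pairs $(P,f_0)$, with $P$ the law of $(X_1,\dots,X_T)$, that satisfy $\mathcal A$.1–$\mathcal A$.3 with $\alpha=\min(s_1,1)$. The Le Cam deficiency is
$$\Delta_T(\sigma)=\inf_{\mathcal K}\sup_{(P,f_0)\in\mathcal C_T}d_{TV}(\mathcal KP,\,Q_{f_0,\sigma}),$$
where $\mathcal K$ runs through all Markov kernels.

**Theorem 3.2** (Sharp threshold)**.**

*(a) Suppose that*
$$\Big(1+\frac1{2a}\Big)\frac1{s_1}+\frac1{s_2}<2\qquad\text{and}\qquad\frac1{s_1}+\frac2{s_2}<2 .$$
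*Then there are $q_0,c>0$, depending on $(a,s_1,s_2)$, such that $\Delta_T(\sigma)=O(T^{-c})$ for all $q\ge q_0$ and $\sigma^2>12M^4$. If $s_2\ge a+1$, the second inequality follows from the first.*

*(b) Suppose that*
$$\Big(1+\frac1{2a}\Big)\frac1{s_1}+\frac1{\max(s_2,a+1)}>2 .$$
*Then $\liminf_T\Delta_T(\sigma)>0$ for every $q$, every $M>0$ and every $\sigma>0$.*

Under (a), every white noise procedure can be applied to the time series, and its risk for any bounded loss changes by $O(T^{-c})$. As $s_2\to\infty$, the critical smoothness in time tends to $\frac12+\frac1{4a}$. This exceeds the classical value $\frac12$ for regression with a known error law (Brown and Low, 1996).

### 3.3 Credible sets and posterior contraction

For a prior $\Pi$ let $\Pi_T(\mathrm df)\propto L_T(f)\Pi(\mathrm df)$. Improper priors are allowed if this posterior is well defined.

**Corollary 3.3.** *Under the conditions of Theorem 3.1 the following hold, with $C$ independent of $\Pi$.*

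*(a) $\Pi_T$ can be coupled so that, with probability at least $1-C\epsilon_T$, it equals the posterior given an exact observation from $N(\theta(f_0),V/T)$.*

*(b) Draw $(P,f_0)$ from any distribution on pairs satisfying these conditions, and let $\Pi$ be the marginal law of $f_0$. Then $\mathrm E\,d_{TV}(\Pi_T,\mathcal L(f_0\mid Y))\le C\epsilon_T$. Every credible set of level $1-\gamma$ computed from $Y$ contains $f_0$ with probability within $C\epsilon_T$ of $1-\gamma$.*

*(c) Let $\Pi$ be flat on $\mathcal S_{B,H}$ and let $A\subset\mathbb R^d$ be any Borel set. For fixed $(P,f_0)$, the set $\{f:Y-\theta(f)\in A\}$ contains $f_0^{B,H}$ with probability within $C\epsilon_T$ of its posterior probability.*

Part (c) covers simultaneous bands, $L_2$-balls and intervals for linear functionals of $f_0^{B,H}$.

To illustrate (a), we use a block prior in the spirit of Gao and Zhou (2016). Take $V=\sigma^2I$ with $\sigma^2=12M^4+\eta$. Let $B=H=b=2^J\asymp T^\rho$ and $n\asymp T^{1-\rho}$, where $\rho=D/(3D+1)$. The nested spaces $\mathcal S_{2^{j_1},2^{j_2}}$, $0\le j_1,j_2\le J$, split $\mathcal S_{B,H}$ into orthogonal increments $E_j$, $j=(j_1,j_2)$, of dimensions $d_j$. Let $\Pi$ be the product over $j$ of the measures
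$$(\text{unit mass at }0)+e^{-4d_j}\big(T/(2\pi\sigma^2)\big)^{d_j/2}\,\mathrm{Leb}_{E_j}.$$

**Corollary 3.4** (Adaptive contraction)**.** *Let $q>8D+4$ and $s_1,s_2\in[1,D]$, and put $r_T=T^{-1/(2+1/s_1+1/s_2)}$. For every sequence $M_T\to\infty$,*
$$\sup_{\mathcal C_T}\mathrm E\,\Pi_T\big(\|f-f_0\|_{L_2}>M_Tr_T\big)\to0 .$$

This is the familiar optimal rate for anisotropic smoothness (Neumann and von Sachs, 1997). It is attained without knowledge of $(s_1,s_2)$, and it equals $T^{-1/4}$ for $s_1=s_2=1$.

### 3.4 Model selection: testing stationarity by Bayes factors

Let $V=\sigma^2I$. In the stationary model, $f$ is a function of frequency alone with an arbitrary proper prior. In the non-stationary model an independent term $k\sim\Pi_1$ is added, where $\Pi_1$ is any proper prior on functions with $\int_0^1k(u,\cdot)\,\mathrm du=0$. Let $\mathrm{BF}$ be the Bayes factor, based on $L_T$, in favor of non-stationarity.

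**Corollary 3.5.** *Under the conditions of Theorem 3.1, if $f_0$ does not depend on $u$, then $\mathrm P(\mathrm{BF}\ge x)\le1/x+C\epsilon_T$ for all $x>0$.*

This remains true when the higher-order structure of the process changes over time.

## 4 Discussion and outlook

The tv-PSD of a nonlinear process admits a likelihood that is correct in total variation, although the law of the process is never modelled. For $s_2\ge a+1$, Theorem 3.2 locates the boundary of the region in which the complete white noise model can be recovered.

The boundary itself is not covered, and for $s_2<a+1$ a gap remains between the two parts of the theorem. The comparison with white noise is one-sided, since a non-Gaussian series carries information beyond its spectrum. We assume a causal representation and more than the four moments used by Tang et al. (2023). Data-driven choices of $V$ and $b$, and the finite-sample behavior of the method, have not been studied here.

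# Supplementary material

We write $\mathcal F_s=\sigma(\varepsilon_j:j\le s)$ and $\mathcal P_s=\mathrm E[\cdot\mid\mathcal F_s]-\mathrm E[\cdot\mid\mathcal F_{s-1}]$. Then $\mathcal P_sQ=\mathrm E[Q-Q^{(s)}\mid\mathcal F_s]$. For real martingale differences $D_s$ and $r\ge2$ we use the inequality (Rio, 2009)
$$\Big\|\sum_sD_s\Big\|_r^2\le(r-1)\sum_s\|D_s\|_r^2 .\tag{S.1}$$

## A Locally stationary time series

Suppose that there are centered stationary causal processes $\tilde X_t(u)$, driven by the same innovations, with
$$\|X_t-\tilde X_t(u)\|_2\le M(|u-t/T|+1/T)^\alpha .$$
Suppose also that $X$ and all $\tilde X(u)$ satisfy $\mathcal A$.1. Then $\mathcal A$.2 holds, with a larger constant, for the autocovariances $c(u,h)$ of $\tilde X(u)$. Indeed,
$$\mathrm EX_tX_{t-h}-c(u,h)=\mathrm E(X_t-\tilde X_t)X_{t-h}+\mathrm E\tilde X_t(X_{t-h}-\tilde X_{t-h}).$$
By duality and Lemma B.1(a), the first term has $\ell_2$-norm in $h$ at most $M\|X_t-\tilde X_t\|_2$. The second is at most $\Theta(h)\|X_{t-h}-\tilde X_{t-h}\|_2$ in modulus, and $\sum_h\Theta(h)^2<\infty$.

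In particular, the linear processes of Tang et al. (2023) are covered with $a=\alpha=1$ if the innovations have $q$ moments and the filters are causal and dominated by a sequence $\bar a_j$ with $\sum_jj\bar a_j<\infty$.

## B Proofs

### B.1 Auxiliary results

The following bounds are of a standard type; compare Liu and Wu (2010).

**Lemma B.1.** *Under $\mathcal A$.1, for every vector $v$ and every symmetric matrix $A$:*

*(a) $\|v^\top X\|_r\le\sqrt{r-1}\,M|v|$ for $2\le r\le q$.*

*(b) $\|X^\top AX-\mathrm EX^\top AX\|_r\le2\sqrt{(r-1)(2r-1)}\,M^2\|A\|_F$ for $2\le r\le q/2$.*

*Proof.* We have $\|\mathcal P_sv^\top X\|_r\le\sum_t\delta(t-s)|v_t|$, so (a) follows from (S.1) and Young's convolution inequality. For $Q=X^\top AX$ we have $Q-Q^{(s)}=(X-X^{(s)})^\top A(X+X^{(s)})$. Hölder's inequality and (a) give
$$\|\mathcal P_sQ\|_r\le2\sqrt{2r-1}\,M\sum_t\delta(t-s)|A_{t\cdot}| .$$
Now apply (S.1) and Young's inequality again. □

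*Proof of Lemma 2.2.* The homogeneous parts of $F$ satisfy $\sum_i\partial_iF_k=F_{k-1}$. Hence $F(x)=e^{\bar x}F(y)+O(|x|^{R+1})$, where $y=x-\bar x\mathbf1\in\mathbf1^\perp$. On $\mathbf1^\perp$ we have $F_1=0$ and $F_2(y)=-\tau_0|y|^2/2$ with $\tau_0=1/(R(R-1))$. Therefore
$$F(y)e^{\tau_0|y|^2/2}=1+G(y)+O(|y|^{R+1}),$$
where the polynomial $G$ has only terms of degrees $3,\dots,R$.

For large $L$ we seek a random vector $\zeta\in\mathbf1^\perp$ with
$$\mathrm Ee^{\zeta^\top y}=e^{|y|^2/2}\big(1+L^{5/4}G(y/\sqrt L)\big)+O(|y|^{R+1}).$$
This prescribes the moments of degree at most $R$, and they differ from the standard Gaussian moments by $O(L^{-1/4})$.

The product Gauss–Hermite rule with $R+1$ nodes per coordinate has positive weights and reproduces these Gaussian moments. The monomials of degree at most $R$ are linearly independent on its nodes. The linear map from weights to moments is therefore onto, and a perturbation of order $L^{-1/4}$ of the weights produces the required moments. For large $L$ the weights stay positive, so $\zeta$ exists.

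Let $(w,\tau)=(\mathbf1/R+\sqrt L\zeta,\ \tau_0+L)$ with probability $L^{-5/4}$, and $(w,\tau)=(\mathbf1/R,\tau_0)$ otherwise. Then (2.1) holds and $\mathrm E\tau=\tau_0+L^{-1/4}$. Take $L$ large. □

The next proposition is a Lindeberg argument whose constant does not depend on the dimension.

**Proposition B.2.** *Let $Z_{g,i}\in\mathbb R^d$ be any random vectors, independent of the weights and of $\xi$. Suppose that in lexicographic order they are adapted to a filtration and have non-random conditional means $\mu_{g,i}$ given the past. Define $S,\Gamma$ by (2.2) and put $\bar\mu_g=R^{-1}\sum_i\mu_{g,i}$. For $\gamma>0$, the total variation distance between the law of $S+(V-\Gamma)_+^{1/2}\xi$ and $N(\sum_g\bar\mu_g,V)$ is at most*
$$\mathrm P(V-\Gamma\not\succeq\gamma I)+C_\gamma\sum_{g,i}\big(\mathrm E|Z_{g,i}-\bar\mu_g|^p+|\mu_{g,i}-\bar\mu_g|^2\big).$$

*Proof.* Because $\sum_iw_i=1$, we may subtract $\bar\mu_g$ from each $Z_{g,i}$ and assume $\bar\mu_g=0$. We may also assume $V\succeq\gamma I$. Fix a measurable $\phi:\mathbb R^d\to[0,1]$ and put $\Psi(x,A)=\mathrm E\phi(x+A_+^{1/2}\xi)$.

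Let $\partial_v$ denote the derivative in $x$ along $v$. If $A\succeq\gamma I/2$, write $N(0,A)$ as the $k$-fold convolution of $N(0,A/k)$ and differentiate each factor once. This gives
$$|\partial_{v_1}\cdots\partial_{v_k}\Psi(x,A)|\le(2k/\gamma)^{k/2}|v_1|\cdots|v_k|.\tag{B.1}$$

*One step.* Fix $x$, $A\succeq\gamma I$ and $z=(z_1,\dots,z_R)$, and let $\rho=\max_i|z_i|$. Define
$$\varphi(t)=\Psi\Big(x+t\sum_iw_iz_i,\ A-t^2\tau\sum_i(z_i-\bar z)(z_i-\bar z)^\top\Big).$$
As $(w,\tau)$ is bounded, there is $\rho_0\in(0,1]$ such that the second argument dominates $\gamma I/2$ whenever $\rho\le\rho_0$ and $|t|\le1$.

For such $\rho$ put $P_1=\sum_iw_i\partial_{z_i}$ and $P_2=\frac\tau2\sum_i\partial_{z_i-\bar z}^2$. By the heat equation, differentiation in $t$ acts on $\Psi$ as $P_1-2tP_2$. So $\varphi^{(R+1)}$ is a combination of terms $P_1^jP_2^k\Psi$ with $j+2k\ge R+1$, and it is $O(\rho^{R+1})$ by (B.1).

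Moreover, the Taylor coefficients of $\varphi$ at $0$ are those of the formal series $\exp(tP_1-t^2P_2)\Psi(x,A)$. By (2.1), its Taylor polynomial of degree $R$, evaluated at $t=1$ and averaged over $(w,\tau)$, equals
$$\mathcal T(z):=F(\partial_{z_1},\dots,\partial_{z_R})\Psi(x,A).$$
For $\rho>\rho_0$ we simply use $|\varphi(1)|+|\mathcal T(z)|\le C\rho^R$. Since $R<p\le R+1$, in both cases
$$|\mathrm E_{w,\tau}\varphi(1)-\mathcal T(z)|\le C\rho^p .$$

The function $\mathcal T$ is affine in each $z_i$. By successive conditioning, the mean of $\mathcal T(Z_{g,1},\dots,Z_{g,R})$ given the past of group $g$ is $\mathcal T(\mu_{g,1},\dots,\mu_{g,R})$. Its linear term vanishes because $\bar\mu_g=0$. Hence it differs from $\Psi(x,A)$ by at most $C\sum_i(|\mu_{g,i}|^2+|\mu_{g,i}|^p)$.

*Summation.* Let $S_g,\Gamma_g$ be the sums (2.2) over the first $g$ groups, and put $\Psi_g=\Psi(S_g,V-\Gamma_g)$. Let $g^*$ be the first $g$ with $V-\Gamma_g\not\succeq\gamma I$, or $n$ if there is none. Since $\Gamma_g$ increases,
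$$|\mathrm E\Psi_n-\mathrm E\Psi_{g^*}|\le\mathrm P(V-\Gamma\not\succeq\gamma I).$$
Finally, $\mathrm E\Psi_{g^*}-\Psi_0=\sum_g\mathrm E[1\{g^*\ge g\}(\Psi_g-\Psi_{g-1})]$. Apply the one-step bound to each term, conditionally on the past and on the earlier weights. □

### B.2 Martingale approximation and concentration

We return to the vectors of Definition 1. In proving the total variation bound we may assume that $\epsilon_T$ is below a small constant.

Write $c=(g,i)$ for a cell, $l_c$ for its first point and $c^\circ$ for the cell without its first $b$ points. Put $\mu_c=\mathrm EZ_c$ and $\delta_b(j)=\delta(j)1\{j>b\}$. The vector $Z_c$ involves only the $X_t$ with $t\in c^\circ$. It is supported on the $DH$ coordinates of one block, and each of these has the form
$$\upsilon\sum_{t\in\mathrm{core}(c)}X_tX_{t-h}\qquad\text{with }|\upsilon|\le C\sqrt{B/T}.\tag{B.2}$$

By $\mathcal A$.2, for $u\in J_g$ the function $\mathrm EI_c$ is within $Cn^{-\alpha}$ of $\sum_{h<H}\nu_hc(u,h)e_h$ in $L_2[0,1]$. Bessel's inequality gives
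$$|\mu_c-\bar\mu_g|^2\le C\epsilon_T^2/n,\qquad\Big|\sum_g\bar\mu_g-\sqrt T\theta(f_0)\Big|\le C\epsilon_T .\tag{B.3}$$

We use two approximations of $Z_c$. With $\rho_c=\mathrm E[Z_c\mid\mathcal F_{l_c-1}]-\mu_c$, let
$$Z_c'=Z_c-\rho_c,\qquad Z_c''=\mathrm E[Z_c\mid\varepsilon_s,\ s\in c].$$
The $Z'_c$ satisfy the hypothesis of Proposition B.2, and the $Z_c''$ are independent. Lemma B.1(b), (B.2), (B.3) and Minkowski's inequality yield
$$\|Z_c'-\bar\mu_g\|_p^2+\|Z_c''-\bar\mu_g\|_p^2\le CBH/n .\tag{B.4}$$

The next bound does not contain the number $H$ of lags. This is what makes the threshold in Theorem 3.2(a) sharp.

**Proposition B.3.** *For all numbers $|\omega_c|\le1$,*
$$\mathrm E\Big|\sum_c\omega_c\rho_c\Big|^2+\sum_c\mathrm E|\rho_c|^2\le CBb^{-2a}.$$

*Proof.* Fix $s<l_c$ and a set $\mathcal W\subset c^\circ$ with at most $H$ elements. Let $\mathbf C=(\mathrm E[X_iX_j\mid\mathcal F_s])_{i,j\in\mathcal W}$. Lemma B.1(a) gives $\|\mathrm E\mathbf C\|\le M^2$. Each entry satisfies
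$$\|\mathbf C_{ij}-\mathrm E\mathbf C_{ij}\|_2\le M\sum_{r\le s}\big(\delta(i-r)+\delta(j-r)\big)\le2M\Theta(b).$$
Since $H\le b$ and $a\ge1$, it follows that $(\mathrm E\|\mathbf C\|^2)^{1/2}\le M^2+2MH\Theta(b)\le C$.

For any $\Delta\in L^4$, duality and the conditional Cauchy–Schwarz inequality give
$$\mathrm E\sum_{i\in\mathcal W}\big(\mathrm E[\Delta X_i\mid\mathcal F_s]\big)^2\le\mathrm E\big(\|\mathbf C\|\,\mathrm E[\Delta^2\mid\mathcal F_s]\big)\le C\|\Delta\|_4^2 .\tag{B.5}$$
The same holds with $X_i^{(s)}$ in place of $X_i$, because the corresponding matrix is $(\mathrm E[X_iX_j\mid\mathcal F_{s-1}])_{i,j}$.

With $\Delta_t=X_t-X_t^{(s)}$ we have
$$\mathcal P_s(X_tX_{t-h})=\mathrm E[\Delta_tX_{t-h}\mid\mathcal F_s]+\mathrm E[\Delta_{t-h}X_t^{(s)}\mid\mathcal F_s].$$
Sum over the core and collect terms according to the index of $\Delta$. For each such index, (B.5) bounds the resulting vector indexed by $h$. By (B.2),
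$$\|\mathcal P_sZ_c\|_2\le C\sqrt{B/T}\sum_{t\in c}\delta_b(t-s),\qquad s<l_c .$$
Now $\rho_c=\sum_{s<l_c}\mathcal P_sZ_c$. Orthogonality in $s$ and Young's inequality give
$$\mathrm E\Big|\sum_c\omega_c\rho_c\Big|^2\le\frac{CB}T\sum_s\Big(\sum_{t=1}^T\delta_b(t-s)\Big)^2\le CB\,\Theta(b)^2 .$$
In the same way $\mathrm E|\rho_c|^2\le CB(\ell/T)\Theta(b)^2$, and there are at most $T/\ell$ cells. □

Let $\mathbf W$ be the matrix with columns $\sqrt{\tau_g}(Z_{g,i}-\bar Z_g)$, so that $\Gamma=\mathbf W\mathbf W^\top$. Primes on $S$, $\Gamma$, $\mathbf W$ and $Y$ indicate that $Z$ is replaced by $Z'$ or $Z''$.

**Proposition B.4.** *We have $\|\Sigma_T\|\le12M^4$ and $\mathrm P(\Gamma'\not\preceq\Sigma_T+\frac34\eta I)\le C\epsilon_T$.*

*Proof.* Let $v=\theta(\phi)$ with $\phi\in\mathcal S_{B,H}$. Then $v^\top Z_c=X^\top A_cX$ for symmetric matrices $A_c$ with disjoint supports. Since $\ell-2b\ge T/(4nR)$,
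$$\|A_c\|_F^2=\frac T{4\pi^2(\ell-2b)}\Big\|\int_{J_g}\phi(u,\cdot)\,\mathrm du\Big\|_{L_2}^2\le R\,\|\phi1_{J_g}\|_{L_2}^2 .$$
Hence $\|R^{-1}\sum_cA_c\|_F\le|v|$. Lemma B.1(b) with $r=2$ gives the first claim.

*Comparison with independent cells.* Let $Q$ be a coordinate (B.2) of $Z_c$. Then
$$Q-Q''=\sum_{s<l_c}\big(\mathrm E[Q\mid\varepsilon_j,j\ge s]-\mathrm E[Q\mid\varepsilon_j,j>s]\big)$$
is a sum of martingale differences in reversed time. The term with index $s$ has $L^p$-norm at most $\|Q-Q^{(s)}\|_p\le C\sqrt{B/T}\sum_{t\in c}\delta_b(t-s)$. By (S.1),
$$\|Z_c-Z_c''\|_p^2\le C(BH/n)b^{-2a}.$$
The same bound holds for $Z'_c-Z''_c$, because $\rho_c=\mathrm E[Z_c-Z_c''\mid\mathcal F_{l_c-1}]$.

The matrix $\mathbf W'-\mathbf W''$ is block diagonal, with $B$ blocks of $nR/B$ columns each. Bound each block by its Frobenius norm. Using $p\ge4$ and $H\le b^a$, we obtain
$$\mathrm E\|\mathbf W'-\mathbf W''\|^4\le CB(Hb^{-2a})^2\le C\epsilon_T^2 .\tag{B.6}$$

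*The mean.* The $Z_c'$ are uncorrelated. So Lemma 2.2 and (B.3) give
$$\mathrm E\Gamma'\preceq(1+\kappa)\,\mathrm{Cov}\Big(\sum_g\bar Z'_g\Big)+C\epsilon_T^2I .$$
By Proposition B.3 the covariance matrix on the right is within $C\epsilon_T$ of $\Sigma_T$. Also $\kappa\|\Sigma_T\|\le\eta/4$. Together with (B.6), this shows that $\mathrm E\Gamma''\preceq\Sigma_T+\eta I/2$ when $\epsilon_T$ is small.

*Fluctuations.* The matrix $\Gamma''$ is a sum of $n$ independent positive semidefinite matrices, one for each $g$. Put $x=c_0/\ln T$ with a small constant $c_0>0$, and replace by zero every summand whose norm exceeds $x$. This can only decrease the mean. By (B.4) and Markov's inequality, it changes the sum with probability at most $Cn(BH\ln T/n)^{p/2}\le C\epsilon_T$.

We apply the matrix Bernstein inequality (Tropp, 2012, Theorem 1.4). For independent centered symmetric $d\times d$ matrices $N_g$ with $\lambda_{\max}(N_g)\le x$ and $\|\sum_g\mathrm EN_g^2\|\le v_0$, it states that
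$$\mathrm P\Big(\lambda_{\max}\Big(\sum_gN_g\Big)\ge t\Big)\le d\exp\Big(-\frac{t^2}{2v_0+2xt/3}\Big).$$
Here we may take $v_0=x\|\mathrm E\Gamma''\|\le Cx$, and $d\le DT$. For $t=\eta/8$ and small $c_0$ the bound is at most $D/T\le C\epsilon_T$.

Thus $\Gamma''\preceq\Sigma_T+\frac58\eta I$ with probability at least $1-C\epsilon_T$. Markov's inequality applied to (B.6) completes the proof. □

### B.3 Proofs of Theorem 3.1 and Theorem 3.2(a)

*Proof of Theorem 3.1.* Apply Proposition B.2 to the $Z_c'$ with $\gamma=\eta/4$. By (B.3), (B.4) and Proposition B.4, the law of $Y'$ is within $C\epsilon_T$ of $N(\theta(f_0),V/T)$.

It remains to compare $Y$ and $Y'$. Given the innovations and the weights, both are Gaussian. If $A'\succeq\gamma I$ and $A$ is symmetric, then
$$d_{TV}\big(N(x,A_+),N(x',A')\big)\le C_\gamma\big(|x-x'|+\|A-A'\|_F\big).$$
This follows from Pinsker's inequality when $\|A-A'\|_F\le\gamma/2$, and it is trivial otherwise.

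On the event $\Gamma'\preceq\Sigma_T+\frac34\eta I$ we have $V-\Gamma'\succeq\gamma I$ and $\|\mathbf W'\|\le C$. On this event the conditional distance is therefore at most
$$C\big(|S-S'|+\|\mathbf W-\mathbf W'\|_F+\|\mathbf W-\mathbf W'\|_F^2\big).$$
The weights are bounded, so Proposition B.3 bounds the expectation of this expression by $C\epsilon_T$. □

*Proof of Theorem 3.2(a).* Put $x=1/(2s_1)$, $y=1/(2s_2)$ and $z=\max(y,x/(2a))$. The two hypotheses together say that $x+y+z<1$.

If $s_2\ge a+1$, the first hypothesis suffices. Indeed, either $z=x/(2a)$, or $x<2ay$ and then $x+2y<(2a+2)y\le1$.

We also have $z+1/(2\alpha)<1$. For $s_1\le1$ this holds because $1/(2\alpha)=x$. For $s_1>1$ it holds because $z<1/2$.

For small $\epsilon>0$ choose
$$B\asymp T^{x+\epsilon},\qquad H\asymp T^{y+\epsilon},\qquad b\asymp T^{z+2\epsilon},\qquad n\asymp T^{1-z-3\epsilon}.$$
Then $\sqrt Tn^{-\alpha}$, $\sqrt Bb^{-a}$ and $BH/n$ decay polynomially. Hence so does $\epsilon_T$ for large $q$.

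Take $V=\sigma^2I$ and $\eta=\sigma^2-12M^4$. Complete the basis of $\mathcal S_{B,H}$ to an orthonormal basis of $L_2$, and append independent $N(0,\sigma^2/T)$ coordinates to $Y$. The law of the result is within $C\epsilon_T$ of $Q_{f_0^{B,H},\sigma}$. The distance from this law to $Q_{f_0,\sigma}$ is at most $\sqrt T\|f_0-f_0^{B,H}\|_{L_2}/\sigma$, which decays polynomially by $\mathcal A$.3. □

### B.4 Proof of Theorem 3.2(b)

We construct processes with two parameters. The first, $\omega$, moves the spectrum. The second, $\Omega$, creates fourth-order dependence and does not affect the covariances. We show that a kernel which transmits $\omega$ must also transmit $\Omega$, whereas $Q_{f_0,\sigma}$ does not depend on $\Omega$. Notation introduced in this subsection is local, and constants may depend on $\sigma$.

Multiplying $X$ by $c\in(0,1]$ maps the class with constant $M$ into the class with constant $cM$, and it only rescales $\sigma$. So we may take $M$ as large as we like. We may also assume $s_2\ge a+1$, since increasing $s_2$ shrinks the class.

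**Step 1: Scales.** Put $x=1/(2s_1)$, $y=1/(2s_2)\le1/(2a+2)$ and $z=(1-y)/(2a+1)\ge y$. The hypothesis reads $x>2az$. Since $2az\ge1/2$, we have $\alpha=s_1<1$. Choose $\epsilon>0$ with $2\epsilon<\min(y,x-2az)$, and set
$$B=\lfloor T^{2az+2\epsilon}\rfloor,\quad H=\lfloor T^{y-\epsilon}\rfloor,\quad b=\lfloor T^z\rfloor,\quad K=BH,\quad m=T/B .$$
Then $B=o(T^x)$, $H=o(b)$, $b=o(m)$, and
$$Kb/T\asymp T^\epsilon,\qquad\sqrt B\,b^{-a}\asymp T^\epsilon .\tag{B.7}$$

**Step 2: The processes.** Let $\varepsilon_t=(\zeta_t,\xi_t)$ consist of a random sign and an independent standard normal variable. On block $\beta$ put $\psi_\beta(u)=\sqrt{2B}\sin(\pi(Bu-\beta+1))$, and let $\psi_\beta$ vanish elsewhere. For $t/T$ in block $\beta$ define
$$W_t=T^{-1/2}\psi_\beta(t/T)\,(\zeta_{t-1},\dots,\zeta_{t-H})^\top .$$
Its entries are bounded by $\sqrt{2/m}$. Split the times of each block into cells of length at most $b$, using at most $2T/b$ cells in total.

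The parameters are $\omega_\beta\in[-1,1]^H$ and $\Omega_\beta\in[-1,1]^{H\times H}$ for $\beta=1,\dots,B$. Put $\gamma=b^{-a-1}/\ln T$ and $\kappa=\gamma m/H$. For $t,t'$ in the same cell of block $\beta$ let
$$S_{tt'}=\kappa\big(W_t^\top(\Omega_\beta+\Omega_\beta^\top)W_{t'}-\mathrm E\,W_t^\top(\Omega_\beta+\Omega_\beta^\top)W_{t'}\big),$$
and let $S_{tt'}=0$ otherwise.

Lemma B.1(b), applied to the signs, gives $\|S_{tt'}\|_{2q}\le C\gamma$. Deterministically $|S_{tt'}|\le CH\gamma$. So the submatrix $S_c$ of each cell satisfies $\|S_c\|_F\le CbH\gamma\le1/8$ for large $T$.

Let $I+N$ be the lower triangular Cholesky factor of $I+S$, and define
$$X_t=\zeta_t+K^{-1/2}W_t^\top\omega_\beta+U_t,\qquad U=(I+N)\xi .$$
Row $t$ of $N$ depends only on the $\zeta_s$ with $s<t$. Hence $X$ is causal, and it is centered.

**Step 3: Membership in $\mathcal C_T$.** Given $\zeta$ we have $U\sim N(0,I+S)$, and $\mathrm ES=0$. It follows that $\mathrm EX_tX_{t-h}=c(t/T,h)+O(1/T)$ uniformly, where
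$$c(u,0)=2,\qquad c(u,h)=(TK)^{-1/2}\sum_\beta\psi_\beta(u)\,\omega_{\beta h}\quad(1\le h\le H),$$
and $c(u,h)=0$ for $h>H$.

The vector $(c(u,h))_{h\ge1}$ has norm at most $\sqrt{2/T}=o(H^{-s_2})$. Its Lipschitz constant in $u$ is at most $\pi B\sqrt{2/T}$. So its Hölder constant of order $s_1$ is $O(B^{s_1}T^{-1/2})=o(1)$. This proves $\mathcal A$.2 and $\mathcal A$.3.

For $\mathcal A$.1, let $\mathrm{low}(A)$ be the strictly lower triangular part of $A$ plus half its diagonal. The map $A\mapsto\mathrm{low}(S_c-AA^\top)$ is a contraction of the ball $\|A\|_F\le2\|S_c\|_F$, and its fixed point is $N_c$. Thus $\|N_c-\mathrm{low}(S_c)\|_F\le4\|S_c\|_F^2$, and
$$\big\|((N-\mathrm{low}(S))\xi)_t\big\|_q\le Cb^2\gamma^2\le C\gamma .$$

Next consider $(\mathrm{low}(S)\xi)_t$. Replacing $\xi_s$ changes it by $O(\gamma)$ in $L^q$. Replacing $\zeta_s$ changes $S_{tt'}$ only if $1\le t-s\le H$ or $1\le t'-s\le H$. That change is a bounded multiple of a linear form in at most $2H$ signs with coefficients $O(\gamma/H)$, so it is $O(\gamma/\sqrt H)$ in $L^q$. The $\xi_{t'}$ are independent of the signs. Therefore $(\mathrm{low}(S)\xi)_t$ changes by $O(\gamma\sqrt{b/H})$ if $t-s\le H$, and by $O(\gamma)$ otherwise.

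Including the term $K^{-1/2}W_t^\top\omega_\beta$, we get $\delta(0)\le C$ and, for $j\ge1$,
$$\delta(j)\le C\gamma\,1\{j\le2b\}+C\big(\gamma\sqrt{b/H}+(TH)^{-1/2}\big)1\{j\le H\}.$$
Hence, for $k\ge1$,
$$\Theta(k)\le Cb\gamma\,1\{k\le2b\}+C\sqrt{H/T}\,1\{k\le H\}.$$
This is at most $Ck^{-a}$, because $b\gamma\le b^{-a}$ and $H^{2a+1}\le T$.

**Step 4: Integration by parts.** Suppose that, for some large $T$, a kernel has error at most $c_0$ on $\mathcal C_T$. The constant $c_0>0$ is fixed below. Let $v_{\beta h}$ be $\sqrt T/\nu_1$ times the coefficient of its output along $\psi_\beta(u)e_h(\lambda)$, for $1\le h\le H$. Under $Q_{f_0,\sigma}$ these variables are independent with laws $N(K^{-1/2}\omega_{\beta h},\sigma^2/\nu_1^2)$.

Draw all entries of $\omega$ and $\Omega$ independently from the density proportional to $(1-t^2)^5$ on $[-1,1]$. Its negative logarithmic derivative is $\mathfrak s(t)=10t/(1-t^2)$. Under this density $\mathrm E\mathfrak s=0$, $\mathrm E[t\mathfrak s(t)]=1$ and $\mathrm E(\mathfrak s^4+\mathfrak s'^2)<\infty$.

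Let $\mathbb P$ be the joint law of all variables, with expectation $\mathrm E$. Let $\mathbb Q$ be the law of $(\omega,\Omega,v)$ when the output is replaced by exact white noise. On $(\omega,\Omega,v)$ the two laws are within $c_0$ of each other.

Define the operators
$$\mathcal D_1=K^{-1/2}\sum_{\beta,h}v_{\beta h}\frac\partial{\partial\omega_{\beta h}},\qquad\mathcal D_2=(KH)^{-1/2}\sum_{\beta,h,h'}v_{\beta h}v_{\beta h'}\frac\partial{\partial\Omega_{\beta hh'}} .$$
Let $A_1$ and $A_2$ be the same sums with the derivatives replaced by $\mathfrak s(\omega_{\beta h})$ and $\mathfrak s(\Omega_{\beta hh'})$. By independence, $\mathrm E_{\mathbb Q}A_1=1$ and $\mathrm E_{\mathbb Q}(A_1^2+A_2^2)\le C$.

Let $\mathcal V$ be the event on which
$$\sum_{\beta,h}v_{\beta h}^4\le C_1K,\qquad\max_{\beta,h}|v_{\beta h}|\le\ln T,\qquad\max_\beta\sup_\lambda\Big|\sum_hv_{\beta h}e^{\mathrm ih\lambda}\Big|^2\le H\ln^2T .$$
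For a suitable $C_1$ we have $\mathbb Q(\mathcal V)\to1$. This follows from Chebyshev's inequality and Gaussian tail bounds. For the last condition, note that the supremum of a trigonometric polynomial of degree $H$ is at most twice its maximum over a grid of $O(H)$ points.

Take $\chi\in C^1(\mathbb R)$ with $1_{[-1,1]}\le\chi\le1_{[-3,3]}$ and $|\chi'|\le1$. For $L\ge1$ put $g=1_{\mathcal V}\,\chi(A_1/L)\,\chi(A_2/L)$.

Let $\Lambda$ be the log-density of $X$ given $(\zeta,\omega,\Omega)$. The kernel sees only $X$. Hence the density of $(\omega,\Omega)$ given $(\zeta,X,v)$ is proportional to $e^\Lambda$ times the prior, which vanishes on the boundary. Integrating by parts, as in the van Trees inequality (Gill and Levit, 1995), we obtain
$$\mathrm E[g\,\mathcal D_i\Lambda]=\mathrm E[gA_i]-\mathrm E[\mathcal D_ig],\qquad i=1,2.\tag{B.8}$$

The parameters have the prior as their law under $\mathbb P$. The definition of $\mathcal V$ and the Cauchy–Schwarz inequality therefore give
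$$\mathrm E|\mathcal D_1g|\le\frac1{LK}\,\mathrm E\Big[1_{\mathcal V}\sum_{\beta,h}v_{\beta h}^2|\mathfrak s'(\omega_{\beta h})|\Big]\le\frac CL,\qquad\mathrm E|\mathcal D_2g|\le C\ln^4T .$$
Furthermore $\mathrm E_{\mathbb Q}[gA_1]\ge1-C/L-o(1)$ and $|\mathrm E[gA_1]-\mathrm E_{\mathbb Q}[gA_1]|\le6Lc_0$. Fix a large $L$ and then put $c_0=1/(24L)$. For large $T$, (B.8) yields
$$\mathrm E[g\,\mathcal D_1\Lambda]\ge\tfrac12,\qquad\mathrm E[g\,\mathcal D_2\Lambda]\le C\ln^4T .\tag{B.9}$$

**Step 5: The contradiction.** Put $\tilde U=(I+S)^{-1}U$ and $r_t=W_t^\top v_\beta$. A subscript $c$ denotes restriction to a cell. Let $G_c$ be the average of $r_cr_c^\top$ over independent signs $\zeta$, with $v$ held fixed. Differentiating the Gaussian log-density gives
$$\mathcal D_1\Lambda=\frac1K\sum_c\tilde U_c^\top r_c ,$$
$$\mathcal D_2\Lambda=\frac\kappa{\sqrt{KH}}\sum_c\Big((\tilde U_c^\top r_c)^2-\tilde U_c^\top G_c\tilde U_c-r_c^\top(I+S_c)^{-1}r_c+\mathrm{tr}\big((I+S_c)^{-1}G_c\big)\Big).$$

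The trace is nonnegative. Up to factors bounded by $\sqrt{2/m}$, the sequence $r$ is the convolution of $v_\beta$ with $\zeta$. So on $\mathcal V$ Parseval's identity gives
$$\|G_c\|\le2(H/m)\ln^2T,\qquad\sum_tr_t^2\le CK\ln^2T .$$
Also $\|(I+S_c)^{-1}\|\le2$ and $\mathrm E|\tilde U|^2\le2T$. The two subtracted sums, multiplied by $g$, thus have expectation at most $CK\ln^2T$.

There are at most $2T/b$ cells and $0\le g\le1$. The first inequality of (B.9) and the Cauchy–Schwarz inequality give
$$\mathrm E\Big[g\sum_c(\tilde U_c^\top r_c)^2\Big]\ge\frac b{2T}\Big(\frac K2\Big)^2 .$$
By (B.7) this dominates $K\ln^2T$. Hence, for large $T$,
$$\mathrm E[g\,\mathcal D_2\Lambda]\ge\frac\kappa{\sqrt{KH}}\cdot\frac{K^2b}{16T}=\frac{\sqrt B\,b^{-a}}{16\ln T}\asymp\frac{T^\epsilon}{\ln T}.$$
This contradicts the second inequality of (B.9). Therefore $\liminf_T\Delta_T(\sigma)\ge c_0$. □

### B.5 Proofs of the corollaries and of Proposition 2.1

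*Proof of Corollary 3.3.* Part (a) follows from a maximal coupling in Theorem 3.1.

In (b), the joint law of $(f_0,Y)$ is within $C\epsilon_T$ of the joint law in the Gaussian model, where $\Pi_T$ is the true conditional law. This gives the coverage statement. The expected distance between the two conditional laws is at most the distance between the joint laws plus the distance between the marginals of $Y$.

In (c), the posterior probability and the coverage probability in the Gaussian model both equal $N(0,V/T)(A)$. □

*Proof of Corollary 3.4.* The condition $q>8D+4$ gives $\epsilon_T\to0$, so we may work in the Gaussian model. Consider one increment, of dimension $k$. In units of $\sigma/\sqrt T$ its observation is $\vartheta+\xi$ with $\xi\sim N(0,I_k)$.

The posterior gives weight $\varpi$ to $N(\vartheta+\xi,I)$ and weight $1-\varpi$ to zero, where $\varpi/(1-\varpi)=\exp(|\vartheta+\xi|^2/2-4k)$. Its expected squared distance from $\vartheta$ is
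$$\mathrm E\big[(1-\varpi)|\vartheta|^2+\varpi(|\xi|^2+k)\big].$$

Since $\mathrm E(1-\varpi)\le\min(1,e^{4k-|\vartheta|^2/4})$, the first term is at most $\min(|\vartheta|^2,16k)$. The second term is always at most $2k$. If $|\vartheta|^2\le k$, bound $\varpi$ by the fourth root of the odds, which gives $\varpi\le e^{(|\xi|^2-3k)/4}$. The second term is then at most $3k\,2^{k/2}e^{-3k/4}$. In all cases the sum is at most
$$18\min(|\vartheta|^2,k)+3ke^{-0.4k}.$$

Sum over the increments, using $d_j\ge2^{j_1+j_2-2}$. For all $k_1,k_2\le J$ we obtain
$$\mathrm E\int\|f-f_0\|_{L_2}^2\,\Pi_T(\mathrm df)\le C\big(2^{k_1+k_2}/T+2^{-2k_1s_1}+2^{-2k_2s_2}\big).$$
We may choose $2^{k_i}\asymp r_T^{-1/s_i}$, because $r_T^{-1/s_i}\le T^\rho$. The bound becomes $Cr_T^2$, and Markov's inequality finishes the proof. □

*Proof of Corollary 3.5.* The projection of a time-constant function on $\mathcal S_{B,H}$ is time-constant. Its coefficient vector is thus orthogonal to $\theta(k)$. Hence
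$$\mathrm{BF}=\int\exp\Big(\frac T{\sigma^2}\big(Y^\top\theta(k)-\tfrac12|\theta(k)|^2\big)\Big)\Pi_1(\mathrm dk).$$
This has mean one under $N(\theta(f_0),\sigma^2I/T)$. Apply Markov's inequality and Theorem 3.1. □

*Proof of Proposition 2.1.* Let $N=|\mathcal T_i|=T/i$ and $Q=2\pi\sum_{t\in\mathcal T_i}\mathrm{MI}_t$. The posterior is inverse Gamma with shape $N$. The interval covers $1/(2\pi)$ exactly when $Q$ lies between two Gamma$(N)$ quantiles, which equal $N\pm z\sqrt N+o(\sqrt N)$.

We have $Q=X^\top AX$, where $A$ is symmetric and $\mathrm{tr}A=N$. For $0\le h\le2m$,
$$A_{s,s+h}=\frac1{2m+1}\sum_{t\in\mathcal T_i\cap[s+h-m,\,s+m]}\cos\frac{2\pi hj(t)}{2m+1},$$
and all entries farther from the diagonal vanish.

Let $1\le h\le2m$ and $h'=\min(h,2m+1-h)$. The sum consists of at most three runs of consecutive values of $j$, so $|A_{s,s\pm h}|\le C/h'$.

Now let $m<s\le T-m$. Any $2m$ consecutive times contain each value of $j$ exactly $2/i$ times within $\mathcal T_i$, and the cosines sum to $-1/2$ over $j=1,\dots,m$. The sum defining $A_{s,s\pm h}$ differs from such a complete sum by fewer than $h$ terms, and it has at most $2m+1-h$ terms. Hence $|A_{s,s\pm h}|\le Ch'/m$. Similarly $A_{ss}=1/i+O(1/m)$.

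Let $A_0$ be the matrix of the form $i^{-1}\sum_{t=1}^TX_t^2$. The bounds above give $\|A-A_0\|_F^2=O(T/\sqrt m+m)=o(T)$. Since $\mathrm{tr}A=\mathrm{tr}A_0$,
$$Q-N=i^{-1}\sum_{t=1}^T(X_t^2-1)+o_{\mathrm P}(\sqrt T).$$
So $(Q-N)/\sqrt N$ converges in law to $N(0,(\mu_4-1)/i)$, which gives the stated coverage. □

## References

- Belloni, A. and Oliveira, R. I. (2018). A high dimensional central limit theorem for martingales, with applications to context tree models. arXiv:1809.02741.
- Brown, L. D. and Low, M. G. (1996). Asymptotic equivalence of nonparametric regression and white noise. *Ann. Statist.* 24.
- Butucea, C., Meister, A. and Rohde, A. (2024). Asymptotic equivalence of locally stationary processes and bivariate Gaussian white noise. arXiv:2410.05751.
- Castillo, I. and Nickl, R. (2013). Nonparametric Bernstein–von Mises theorems in Gaussian white noise. *Ann. Statist.* 41.
- Cattaneo, M. D., Masini, R. P. and Underwood, W. G. (2022). Yurinskii's coupling for martingales. arXiv:2210.00362.
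- Choudhuri, N., Ghosal, S. and Roy, A. (2004). Contiguity of the Whittle measure for a Gaussian time series. *Biometrika* 91.
- Dahlhaus, R. (1997). Fitting time series models to nonstationary processes. *Ann. Statist.* 25.
- Dahlhaus, R., Richter, S. and Wu, W. B. (2019). Towards a general theory for nonlinear locally stationary processes. *Bernoulli* 25.
- Gao, C. and Zhou, H. H. (2016). Rate exact Bayesian adaptation with modified block priors. *Ann. Statist.* 44.
- Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1.
- Golubev, G. K., Nussbaum, M. and Zhou, H. H. (2010). Asymptotic equivalence of spectral density estimation and Gaussian white noise. *Ann. Statist.* 38.
- Liu, W. and Wu, W. B. (2010). Asymptotics of spectral density estimates. *Econometric Theory* 26.
- Lou, M., Bresler, G. and Pananjady, A. (2024). Computationally efficient reductions between some statistical models. arXiv:2402.07717.
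- Mammen, E. (1993). Bootstrap and wild bootstrap for high dimensional linear models. *Ann. Statist.* 21.
- McLeish, D. L. (1974). Dependent central limit theorems and invariance principles. *Ann. Probab.* 2.
- Neumann, M. H. and von Sachs, R. (1997). Wavelet thresholding in anisotropic function classes and application to adaptive estimation of evolutionary spectra. *Ann. Statist.* 25.
- Ray, K. (2017). Adaptive Bernstein–von Mises theorems in Gaussian white noise. *Ann. Statist.* 45.
- Rio, E. (2009). Moment inequalities for sums of dependent random variables under projective conditions. *J. Theoret. Probab.* 22.
- Szabó, B., van der Vaart, A. W. and van Zanten, J. H. (2015). Frequentist coverage of adaptive nonparametric Bayesian credible sets. *Ann. Statist.* 43.
- Tang, Y., Kirch, C., Lee, J. E. and Meyer, R. (2023). Bayesian nonparametric spectral analysis of locally stationary processes. arXiv:2303.11561.
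- Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12.
- Vajpeyi, A., Meyer, R., Maturana-Russel, P. and Liu, J. (2026). Multivariate Bayesian P-spline estimation of spectral density matrices, with application to LISA TDI noise. arXiv:2607.04833.
- Wu, W. B. (2005). Nonlinear system theory: another look at dependence. *Proc. Natl. Acad. Sci. USA* 102.
- Yang, J. and Zhou, Z. (2022). Spectral inference under complex temporal dynamics. *J. Amer. Statist. Assoc.* 117.
- Zhou, Z. and Wu, W. B. (2009). Local linear quantile estimation for nonstationary time series. *Ann. Statist.* 37.
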